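\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Rounding corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi(\R^n,\triangle^k)$ be the least number of colors needed to color $\R^n$ without a monochromatic regular $k$-dimensional simplex of unit side. This number grows exponentially with $n$, but in all known lower bounds the base of the exponent tends to $1$ as $k$ grows. Kupavskii, Sagdeev and Zakharov asked whether the true base does so too.

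We show that it tends to $2$. More precisely, for every fixed $k$ we prove that $\chi(\R^n,\triangle^k)\ge\big(1+\sqrt{1+1/k}+o(1)\big)^n$, and we give a coloring with $\big(2+O(\frac{\log k}{k})+o(1)\big)^n$ colors. For the equilateral triangle, this raises the base from $1.2599$ to $2.2247$. The lower bound is new even for $k=1$, where it reads $\chi(\R^n)\ge\big(1+\sqrt2+o(1)\big)^n$ and improves the recent bound $(2+o(1))^n$ of Davies.
\end{abstract}

\section{Introduction}

\subsection{Euclidean Ramsey theory}

The \emph{chromatic number} $\chi(\R^n)$ is the least number of colors in a coloring of $\R^n$ where points at distance $1$ always get different colors. Erd\H os et al.~\cite{EGMRSS} initiated the study of the same question for larger configurations. We consider the vertex set $\triangle^k$ of a regular $k$-dimensional simplex of unit side, and write $\chi(\R^n,\triangle^k)$ for the least number of colors that avoids its monochromatic isometric copies. Thus $\chi(\R^n,\triangle^1)=\chi(\R^n)$.

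Frankl and Wilson~\cite{FW} proved that $\chi(\R^n)$ grows exponentially, and Raigorodskii~\cite{Rai} obtained the bound\footnote{In this paper $k$ is fixed, and $o(1)$ refers to $n\to\infty$.} $(1.239...+o(1))^n$. In the other direction, Larman and Rogers~\cite{LR} gave a coloring with $(3+o(1))^n$ colors. Both records were broken in 2026, and the current bounds are
\begin{equation}\label{eq:known}
\big(2+o(1)\big)^n\le\chi(\R^n)\le\big(3\sqrt3/2+o(1)\big)^n .
\end{equation}
The lower bound is due to Davies~\cite{Dav1}, and the upper one to Hoffman~\cite{Hof}, see also~\cite{Dav2}.

Exponential growth of $\chi(\R^n,\triangle^k)$ for every $k$ was established by Frankl and R\"odl~\cite{FR87,FR90}, with bases very close to $1$. For the triangle, Naslund~\cite{Nas} reached $1.0144$. Kupavskii, Sagdeev and Zakharov~\cite{KSZ} then found a concatenation argument that turns unit distance graphs of independence ratio $(\psi+o(1))^{-n}$ into the bound
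\begin{equation}\label{eq:KSZ}
\chi(\R^n,\triangle^k)\ge\big(\psi^{1/(k+1)}+o(1)\big)^n .
\end{equation}
They used $\psi=1.239...$, and a better value was supplied in~\cite{AKKR}. The results of~\cite{Dav1} allow $\psi=2$. To our knowledge this gives the best bounds so far, with bases $1.2599...$ for the triangle and $1.1892...$ for the tetrahedron.

The root in~\eqref{eq:KSZ} appears because every vertex gets its own block of coordinates. We use a different method, which has no such loss.

\begin{Theorem}\label{th:lower}
For all $k\in\N$, we have
\[
\chi(\R^n,\triangle^k)\ge\Big(1+\sqrt{1+1/k}+o(1)\Big)^n
\]
as $n\to\infty$. In particular,
\begin{gather*}
\chi(\R^n)\ge\big(2.4142...+o(1)\big)^n,\qquad \chi(\R^n,\triangle^2)\ge\big(2.2247...+o(1)\big)^n,\\
\chi(\R^n,\triangle^3)\ge\big(2.1547...+o(1)\big)^n .
\end{gather*}
\end{Theorem}

Davies~\cite{Dav1} conjectured that one of the two bases in~\eqref{eq:known} is tight. Theorem~\ref{th:lower} shows that the lower one is not.

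\subsection{Large simplices}

Prosanov~\cite{Pro} proved that $\chi(\R^n,\triangle^k)\le\big(1+\sqrt{2(k+1)/k}+o(1)\big)^n$. This base tends to $1+\sqrt2$ as $k$ grows, while the base in~\eqref{eq:KSZ} tends to $1$. The second open problem of~\cite{KSZ} asks whether $(1+\eps+o(1))^n$ colors suffice once $k$ is large in terms of $\eps$. By Theorem~\ref{th:lower}, the answer is negative. Moreover, that theorem gives the correct limit.

\begin{Theorem}\label{th:upper}
For all $k\ge4$ and $l=\lceil(k+1)/4\rceil$, we have
\[
\chi(\R^n,\triangle^k)\le\Big(\frac{2l}{l-1}\,l^{1/(2l-2)}+o(1)\Big)^n .
\]
\end{Theorem}

Thus both the lower and the upper limit of $\chi(\R^n,\triangle^k)^{1/n}$, as $n\to\infty$, lie between $2+\Omega(1/k)$ and $2+O(\log k/k)$. We do not determine the exact base for any fixed $k$.

\subsection{Dense sets}

Let $m_1(\R^n,\triangle^k)$ be the supremum of the upper densities of measurable subsets of $\R^n$ with no copy of $\triangle^k$. Davies~\cite{Dav1} proved that $m_1(\R^n,\triangle^1)\le(2+o(1))^{-n}$. For larger simplices, Castro-Silva et al.~\cite{CSSV} obtained exponential bounds whose bases again tend to $1$. Our argument gives the following.

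\begin{Theorem}\label{th:density}
For all $k\in\N$, we have $m_1(\R^n,\triangle^k)\le\big(1+\sqrt{1+1/k}+o(1)\big)^{-n}$.
\end{Theorem}

In particular, the inequality $m_1(\R^n,\triangle^1)<2^{-n}$ conjectured by Erd\H os (see~\cite{DL}) holds for all large $n$.

Here is an informal explanation of the constant, in the spirit of Blichfeldt's sphere packing bound~\cite{Bli}. Let the forbidden simplex have side $\sqrt2$. Its circumradius is $\varrho=\sqrt{k/(k+1)}$, and a ball of radius less than $1$ holds only boundedly many points at mutual distances at least $\sqrt2$. Imagine that our set consists of well separated cells, none larger than a ball of radius $\varrho$. Then the neighborhoods of radius almost $1$ of these cells hardly overlap, and they are about $(1+1/\varrho)^n$ times larger than the cells.

A general set has no such cells, so we argue differently. If the set is too dense, then its neighborhoods grow slowly at some radius below $1$, and we can run coupled diffusions that stay close to the set and still move far apart. A Ramsey-type intermediate value lemma then gives an approximately regular simplex of the right size. Finally, we `round' it to an exact one.

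\section{Tools}

Throughout, $m=k+1$, $P=\binom m2$ and $\varrho=\sqrt{k/(k+1)}$. We write $B(z,r)$ for a closed ball. For points $x_1,\dots,x_l$ with centroid $\bar x$, their \emph{spread} is defined by
\[
\spr(x_1,\dots,x_l)^2=\frac1l\sum_a|x_a-\bar x|^2=\frac1{l^2}\sum_{a<b}|x_a-x_b|^2 .
\]
The spread is a seminorm of the tuple, and it does not exceed the radius of any ball containing the points. If all squared distances equal $D$, then the squared spread is $\frac{l-1}{2l}D$.

For the lower bounds, we rescale the forbidden simplex to have side $\sqrt{2n}$. So we look for a common zero of the $P$ functions
\[
q_{ab}(x_1,\dots,x_m)=n-\tfrac12|x_a-x_b|^2,\qquad 1\le a<b\le m .
\]
For measures $\nu_1,\dots,\nu_m$ on $\R^n$ with bounded compactly supported densities, put
\[
\Lambda(\nu_1,\dots,\nu_m)=\int_{\R^P}\Big(\int e^{i\sum t_{ab}q_{ab}}\,d\nu_1\cdots d\nu_m\Big)dt .
\]
If all these measures have density $f$, we write $\Lambda(f)$. Applying Plancherel's theorem in $x_a,x_b$, we see that the inner integral is $O(|t_{ab}|^{-n/2})$ for each pair. Hence for $n>2P$ the image of $\nu_1\times\dots\times\nu_m$ under $(q_{ab})$ has a continuous density, and $\Lambda$ is $(2\pi)^P$ times its value at the origin. In particular, $\Lambda$ is non-negative and monotone in each argument.

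\subsection{From colorings to dense sets}

Color classes need not be measurable. For $k=1$ this obstacle was removed by Davies~\cite{Dav1}. In high dimensions the circle method handles all simplices, much as in the work of Magyar~\cite{Mag}.

\begin{Lemma}\label{lem:transfer}
Let $n$ be large in terms of $k$, and let $L\in\N$. If $\chi(\R^n,\triangle^k)\le r$, then there is a measurable $f:[0,L]^n\to[0,1]$ with $\int f\ge L^n/r$ and $\Lambda(f)=0$.
\end{Lemma}

\begin{proof}
Consider sequences of simplex-free sets $A_j\subset[0,L]^n$, where $A_j$ lies in a translate of $N_j^{-1}\Z^n$ and every positive integer divides $N_j$ for all large $j$. Let $\mathcal K$ be the set of weak limits of the measures $N_j^{-n}\sum_{x\in A_j}\delta_x$. These limits have densities with values in $[0,1]$, and $\mathcal K$ is compact by the diagonal argument. Taking the largest color classes, we find an element of $\mathcal K$ of mass at least $L^n/r$.

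Choose $f\in\mathcal K$ that maximizes $\int f$, then $\int f\phi_1$, then $\int f\phi_2$ and so on, where $(\phi_i)$ is a dense sequence of continuous functions. Then $f$ is not a non-trivial average of elements of $\mathcal K$. Take a sequence $A_j=z_j+N_j^{-1}B_j$ that converges to $f$, with $z_j\in[0,1/N_j)^n$ and $B_j\subset\Z^n$. Split $B_j$ into residue classes modulo a fixed $D$. Along a subsequence the $D^n$ parts, multiplied by $D^n$, converge to elements of $\mathcal K$ with average $f$. So each of these limits equals $f$. In other words, the sets $B_j$ equidistribute in residue classes.

We drop the index $j$ and write $e(x)=e^{2\pi ix}$. For $\theta\in(\R/\Z)^P$, put
\[
S(\theta)=N^{-mn}\sum e\Big(\sum_{a<b}\theta_{ab}\big(nN^2-\tfrac12|x_a-x_b|^2\big)\Big),
\]
where the outer sum is over $x_1,\dots,x_m\in B$ with all $|x_a|^2$ even. Since $A$ is simplex-free, $\int S=0$.

Let $X=LN$. Write a number $\theta\in\R/\Z$ as $\rho+\beta$, where $\rho$ is the fraction with the least denominator $d$ such that $|\beta|\le1/(2dX)$. By Dirichlet's theorem, $d\le2X$. Let $\|\cdot\|$ denote the distance to $\Z$. For an integer $|h|\le X$, we have $\|\theta h\|=|\beta h|$ if $d\mid h$, and $\|\theta h\|\ge\|\rho h\|/2$ otherwise. Hence only $O(H)$ of these $h$ satisfy $\|\theta h\|\le 2/X$, where $H=X/(d(1+X^2|\beta|))\ge2/5$. So the points $\theta x$, $0\le x\le X$, split into $O(H)$ sets that are $1/X$-separated. The large sieve inequality~\cite{Mon} says that for such a set $\{\alpha_i\}$ the matrix $(e(\alpha_iy))_{i,\,0\le y\le X}$ has operator norm $O(\sqrt X)$. Thus $(e(\theta xy))_{0\le x,y\le X}$ has norm $O(\sqrt{XH})$.

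Now write $\theta_{ab}=\rho_{ab}+t_{ab}/(2\pi N^2)$ in this way, with denominators $d_{ab}$. If all points except $x_a,x_b$ are fixed, then $S$ is a bilinear form of the $n$-th tensor power of this matrix. Therefore
\[
|S(\theta)|\le C\min_{a<b}\big(d_{ab}(1+|t_{ab}|)\big)^{-n/2},
\]
where $C$ does not depend on $N$. For $n>4P$, the right-hand side is summable over $\rho$ and integrable over $t$. Each fixed pair $(\rho,t)$ occurs for all large $j$, and by equidistribution $S(\theta)$ tends to $G(\rho)\int e^{i\sum t_{ab}q_{ab}}\prod_a f(x_a)\,dx_a$. Here
\[
G(\rho)=\E\,\mathbf 1\big[\text{all }|v_a|^2\text{ are even}\big]\,e\Big(-\tfrac12\sum\rho_{ab}|v_a-v_b|^2\Big),
\]
with independent uniform residue vectors $v_a$ modulo $2\prod d_{ab}$. Dominated convergence, applied to $(2\pi N^2)^P\int S$, gives $\Lambda(f)\sum_\rho G(\rho)=0$.

Finally, $G(0)=2^{-m}$, and $|G(\rho)|\le d_{ab}^{-n/2}$ for each pair by the orthogonality of characters. So $\sum_{\rho\ne0}|G(\rho)|\le\sum_{d\ge2}d^{2P-n/2}<2^{-m}$ for large $n$, and $\Lambda(f)=0$.
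\end{proof}

\subsection{An intermediate value lemma}

The next lemma concerns an arbitrary, possibly discontinuous, map from a sphere to a Hilbert space. If it sends small sets to small sets and centered $m$-tuples to large ones, then its image contains an almost regular simplex of intermediate size. A related fact about pairs was proved topologically in~\cite{BHHLT}. The idea of shifting a fixed sequence of coefficients along the coordinates comes from Matou\v sek and R\"odl~\cite{MR}.

We use Ramsey's theorem in the form given by Pestov~\cite{Pes}. Let $\mathrm{Aut}(\Q)$ be the group of increasing bijections of the discrete set $\Q$, with the topology of pointwise convergence. Then every continuous action of $\mathrm{Aut}(\Q)$ on a non-empty compact space has a fixed point. The same follows for finite powers of this group.

\begin{Lemma}\label{lem:ivt}
For all $\eps\in(0,1)$ and $\delta,B>0$, there is a finite set $U$ of unit vectors in a Euclidean space with the following property. Suppose that vectors $x_u$, $u\in U$, of a Hilbert space satisfy $|x_u|\le B$ and
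\begin{enumerate}
\item[(i)] $\spr(x_{u_1},\dots,x_{u_l})\le1-\eps$ whenever $u_1,\dots,u_l$ are distinct and form a set of diameter at most $\eps$;
\item[(ii)] $\spr(x_{u_1},\dots,x_{u_m})\ge\varrho+\eps$ whenever $|u_1+\dots+u_m|\le\eps m$.
\end{enumerate}
Then there are distinct $u_1,\dots,u_m\in U$ such that $\big||x_{u_a}-x_{u_b}|^2-2\big|<\delta$ for all $a<b$.
\end{Lemma}

\begin{proof}
Take large $M$ and $N$ with $m\mid N$. Put $c_j=(m\mathbf 1_{m\mid j}-1)/\sqrt{N(m-1)}$ for $j\in[N]$, so that $\sum c_j^2=1$. Let $\mathcal I$ be the set of rational $M\times N$ arrays $\iota$ with strictly increasing rows. They give distinct unit vectors
\[
u(\iota)=M^{-1/2}\sum_{i,j}c_j\,e_{i,\iota_{ij}}\in\ell_2([M]\times\Q).
\]
Suppose that no finite subset of $u(\mathcal I)$ has the required property. By compactness, there is a Gram matrix of vectors $x_\iota$, $\iota\in\mathcal I$, that satisfies the hypotheses and violates the conclusion. All such matrices form a compact set, on which $\Gamma=\mathrm{Aut}(\Q)^M$ acts continuously, one factor for each row. Choose a fixed point. Then $\Gamma$ acts by linear isometries on the closed span of the $x_\iota$, with $gx_\iota=x_{g\iota}$. In particular, $\ip{x_\iota}{x_{\iota'}}$ depends only on the relative order of the entries of $\iota$ and $\iota'$ in each row.

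For $F\subset[M]$, let $\Gamma_F$ be the product of the factors indexed by $F$, and let $E_F$ be the orthogonal projection onto the vectors fixed by $\Gamma_F$. It commutes with $\Gamma$. Let $x$ and $u$ correspond to the array with all rows equal to $(1,\dots,N)$. For $h\in\Z^M$, let $T^h\in\Gamma$ add $h_i$ to the $i$-th row. We claim that
\begin{equation}\label{eq:far}
\ip{x}{T^hx}=\phi(h):=\ip{E_Fx}{T^hE_Fx}\quad\text{if $h_i\ge N$ for all $i\in F$.}
\end{equation}
Indeed, let $h_i\to\infty$ for $i\in F$. This does not change $\ip{x}{T^hx}$ or $E_FT^hx$. For any $\iota$ and any $g\in\Gamma_F$, the products $\ip{x_\iota}{T^hx}$ and $\ip{x_\iota}{gT^hx}$ are eventually constant and equal. So $T^hx$ converges weakly to a vector fixed by $\Gamma_F$, and this vector must be $E_FT^hx$. This proves~\eqref{eq:far}.

Start with $F=\{1\}$, and add an index $i$ to $F$ as long as $|E_Fx|^2-|E_{F\cup\{i\}}x|^2>M^{-2/3}$. In the end, $|F|\le1+B^2M^{2/3}$. Write $E_Fx=E_{F\cup\{i\}}x+w$. The two summands lie in orthogonal $\Gamma$-invariant subspaces, and $|w|^2\le M^{-2/3}$. So changing one coordinate $h_i$ changes $\phi(h)$ by at most $2M^{-2/3}$.

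For $p\in[0,1]$, define random $h^1,\dots,h^m\in\Z^M$ as follows. If $i\in F$, then $h^a_i=aN$. Independently for each $i\notin F$, the tuple $(h_i^1,\dots,h_i^m)$ is a uniform permutation of $[m]$ with probability $p$, and is zero otherwise. By~\eqref{eq:far}, for $a<b$ we have
\[
|T^{h^a}x-T^{h^b}x|^2=2|x|^2-2\phi(h^b-h^a).
\]
Since $\phi$ ignores the coordinates in $F$, the expectation $D(p)$ of this quantity is the same for all pairs. It is a polynomial in $p$. By the Efron--Stein inequality, the variance is at most $8M^{-1/3}$.

For $p=0$, the definition gives any number $l$ of points with all squared distances equal to $D(0)$. The corresponding unit vectors are at squared distance $2|F|/M\le\eps^2$ from each other. So (i) with $l\to\infty$ gives $D(0)<2$.

For $p=1$, note that any $m$ consecutive $c_j$ sum to zero. Hence $\frac1m\sum_aT^{h^a}u$ has squared norm at most $|F|/M+2m^2/N\le\eps^2$. So (ii) gives $\frac{m-1}{2m}D(1)>\varrho^2$, that is, $D(1)>2$.

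Therefore $D(p)=2$ for some $p$. If $M$ is large, then by Chebyshev's inequality all $P$ squared distances differ from $2$ by less than $\delta$ with positive probability. This is a contradiction.
\end{proof}

\subsection{Rounding}

We now turn approximate simplices into exact ones. We need a bound on oscillatory integrals. For a compactly supported probability measure $\mu$ on $\R^n$ and $t>0$, put
\[
\mathcal E_t(\mu)=\iint\exp\Big(t\sqrt{1+t^2}\,\ip y{y'}-\frac{t^2}2\big(|y|^2+|y'|^2\big)\Big)\,d\mu(y)\,d\mu(y').
\]

\begin{Lemma}\label{lem:mehler}
For any two such measures $\mu,\mu'$ and measurable functions $|\omega|,|\omega'|\le1$, we have
\[
\Big|\iint e^{\pm it\ip y{y'}}\omega(y)\omega'(y')\,d\mu(y)\,d\mu'(y')\Big|\le(1+t^2)^{n/4}\sqrt{\mathcal E_t(\mu)\,\mathcal E_t(\mu')}.
\]
\end{Lemma}

\begin{proof}
By conjugation, it suffices to consider the plus sign. Choose $s\in(0,1)$ with $\frac{1+s^2}{1-s^2}=\sqrt{1+t^2}$, and put $w=t(1+s^2)/s$. Let $H_\alpha$ be the orthonormal Hermite polynomials for the Gaussian measure of covariance $I/w$. Mehler's formula states that for complex $|\rho|<1$,
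\[
M_\rho(y,y'):=\sum_\alpha\rho^{|\alpha|}H_\alpha(y)H_\alpha(y')=(1-\rho^2)^{-n/2}\exp\frac{w\big(2\rho\ip y{y'}-\rho^2|y|^2-\rho^2|y'|^2\big)}{2(1-\rho^2)} .
\]
Put $\zeta=\omega e^{-st|y|^2/2}\mu$, and define $\zeta'$ similarly. Our integral equals $(1+s^2)^{n/2}\iint M_{is}\,d\zeta\,d\zeta'$. By the Cauchy--Schwarz inequality for the sum over $\alpha$, the last double integral is at most the geometric mean of $\iint M_s\,d\zeta\,d\bar\zeta$ and $\iint M_s\,d\zeta'\,d\bar\zeta'$ in absolute value. Since $M_s>0$, these can only grow if we replace $\omega,\omega'$ by $1$. They then become $(1-s^2)^{-n/2}\mathcal E_t(\mu)$ and $(1-s^2)^{-n/2}\mathcal E_t(\mu')$.
\end{proof}

In the following statement, it is essential that $\delta$ does not depend on $p$. The proof combines Frostman-type measures, as in Falconer's work on distance sets~\cite{Fal}, with a density increment in the spirit of~\cite{FR87}.

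\begin{Proposition}\label{prop:round}
For every $C>0$ there is $\delta>0$ such that the following holds for all $p>0$ and all $n\ge n_0(k,C,p)$. Let $\nu_1,\dots,\nu_m$ be probability measures on $\R^n$, each with density at most $e^{Cn}$ and supported in a ball of radius $\sqrt n$. Suppose that independent points $x_a\sim\nu_a$ satisfy $\max_{a<b}|q_{ab}|\le\delta n$ with probability at least $p$. Then $\Lambda(\nu_1,\dots,\nu_m)>0$.
\end{Proposition}

\begin{proof}
Let $\eta>0$ be small in terms of $m$, and put $\kappa=1-\eta$ and $\lambda=\eta^{2/3}$. Let $\delta$ be small in terms of $m,\eta$ and $C$. The constants in $O(\eta)$ and $O(\sqrt\eta)$ depend only on $m$. Other implicit constants may depend on all fixed parameters.

\medskip\noindent\emph{Step 1: passing to flat pieces.}
We split each $\nu_a$ greedily. While the remaining part $\nu'$ has mass at least $p/(2m)$, we remove its restriction to a ball $B(c,r\sqrt n)$, $0<r\le1$, that maximizes $r^{-\kappa n}\nu'(B(c,r\sqrt n))$. The maximum is at least $p/(2m)$ and at most $(\sqrt{2\pi e}\,e^C)^nr^{\eta n}$. So $r\ge r_0:=(5e^C)^{-1/\eta}$ for large $n$, and the process terminates.

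By averaging, we can choose one piece of each $\nu_a$ so that $\max|q_{ab}|\le\delta n$ has conditional probability at least $p/2$. Let the $a$-th piece come from the ball $B(c_a,r_a\sqrt n)$. Write $x_a=c_a+r_ay_a$, and let $\mu_a$ be the conditional law of $y_a$. It is supported in $B(0,\sqrt n)$, and by maximality
\begin{equation}\label{eq:frostman}
\mu_a\big(B(z,r\sqrt n)\big)\le r^{\kappa n}\quad\text{for all $z\in\R^n$ and $r>0$.}
\end{equation}
A cap at height $h\ge0$ lies in a ball of radius $\sqrt{n-h^2}$, so for every unit vector $e$,
\begin{equation}\label{eq:cap}
\mu_a\big(\ip ye\ge h\big)\le e^{-\kappa h^2/2}.
\end{equation}
In particular, with probability $1-o(1)$, all $|y_a|^2\ge(1-\eta)n$ and all $|\ip{y_a}{y_b}|\le\delta n$.

Expanding the square, we get
\begin{equation}\label{eq:expand}
\frac{q_{ab}}{r_ar_b}=\ip{y_a}{y_b}-\ell_{ab}(y_a)-\ell_{ba}(y_b)
\end{equation}
for some quadratic functions $\ell_{ab}$. They are $O(n)$ on $B(0,\sqrt n)$, because $|c_a-c_b|=O(\sqrt n)$. For each $a$, cut the shell $(1-\eta)n\le|y|^2\le n$ into $O(n^{m-1})$ cells according to the integer parts of $\ell_{ab}(y)$, $b\ne a$. The cells of $\mu_a$-measure less than $n^{-m}$ have total measure $o(1)$. So there are cells $\Omega_a$ with $\mu_a(\Omega_a)\ge n^{-m}$ whose product contains a tuple with all $|q_{ab}|\le\delta n$ and all $|\ip{y_a}{y_b}|\le\delta n$. Let $g_{ab}$ be the value of $\ell_{ab}(y_a)+\ell_{ba}(y_b)$ at this tuple. Then $|g_{ab}|\le2\delta n/r_0^2$, and
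\begin{equation}\label{eq:target}
\frac{q_{ab}}{r_ar_b}=\ip{y_a}{y_b}-g_{ab}+O(1)\quad\text{on }\Omega_1\times\dots\times\Omega_m .
\end{equation}

\medskip\noindent\emph{Step 2: choosing the best slices.}
A \emph{frame} consists of orthonormal vectors $e_1,\dots,e_d$, where $d\ge0$, and of vectors $w_1,\dots,w_m$ in their span $W$. It defines the slices
\[
S_a=\{y\in\Omega_a:|\ip{y-w_a}{e_j}|\le n^{-2}\text{ for all }j\}
\]
and the errors $E_{ab}=g_{ab}-\ip{w_a}{w_b}$. Its \emph{score} is
\[
\sum_a\Big(\log\mu_a(S_a)+\frac{1-2\eta}2|w_a|^2\Big)-\lambda\sum_{a<b}|E_{ab}|-d .
\]
By~\eqref{eq:cap}, the $a$-th bracket is at most $1-\eta|w_a|^2/2$. The empty frame has score at least $-2P\delta n/r_0^2-m^2\log n$. Fix a frame whose score is within $1$ of the supremum. Since $\delta$ is small, the last two observations give
\begin{equation}\label{eq:small}
d\le\eta^2n,\qquad|w_a|^2\le\eta^2n,\qquad\mu_a(S_a)\ge e^{-\eta^2n}.
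\end{equation}
Let $Z_a=y_a-w_a$, where $y_a$ has the law $\mu_a$ conditioned on $S_a$. Then always $|Z_a|^2=(1+O(\eta))n$, and the projection of $Z_a$ onto $W$ has length at most $n^{-3/2}$.

For a unit vector $e\perp W$, put $I_a(h)=-\log\Pr\big[|\ip{Z_a}e-h|\le n^{-2}\big]$. We may add $e$ to the frame and replace each $w_a$ by $w_a+h_ae$. Comparing the scores, we get that for all real $h_1,\dots,h_m$,
\begin{equation}\label{eq:compare}
\sum_a\Big(\frac{1-2\eta}2h_a^2-I_a(h_a)\Big)+\lambda\sum_{a<b}\big(|E_{ab}|-|E_{ab}-h_ah_b|\big)\le2 .
\end{equation}
The range of $\ip{Z_a}e$ is covered by at most $n^3$ windows of length $2n^{-2}$. So for each $b$ there is a \emph{typical} height $h_b$ with $I_b(h_b)\le3\log n$. Apply~\eqref{eq:compare} with $h_a=h$ and typical heights for all $b\ne a$. We have $\lambda|hh_b|\le h_b^2/8+2\lambda^2h^2$, and the products $\lambda|h_bh_c|$ with $b,c\ne a$ sum to at most $\sum_{b\ne a}h_b^2/8$. Since $4m\lambda^2\le\eta$, we obtain
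\begin{equation}\label{eq:rate}
I_a(h)\ge\frac{1-3\eta}2h^2-O(\log n).
\end{equation}
Summing over the windows, and using that $Z_a$ is almost orthogonal to $W$, we get
\begin{equation}\label{eq:mgf}
K_a(\theta):=\log\E e^{\ip\theta{Z_a}}\le\frac{1+4\eta}2|\theta|^2+O(\log n)\quad\text{for all }\theta\in\R^n .
\end{equation}

\medskip\noindent\emph{Step 3: the errors are small.}
Put $u=\log n$. We claim that all $|E_{ab}|\le2u^2$. Suppose, say, that $|E_{12}|>2u^2$, and let $\sigma$ be the sign of $E_{12}$.

Let $\theta$ be a centered Gaussian vector in $W^\perp$ with variance $u^2/n$ in each direction. Let $Z$ be the projection of $Z_a$ onto $W^\perp$, so that $(1-O(\eta))n\le|Z|^2\le n$, and put
\[
F_a(\theta)=\E_Z\exp\Big(\ip\theta Z-\frac{u^2}{2n}|Z|^2\Big).
\]
Then $\E F_a=1$. If $Z'$ is an independent copy of $Z$, then $\E F_a^2=\E\exp(u^2\ip Z{Z'}/n)\le n^{O(1)}$ by~\eqref{eq:mgf}. By the Paley--Zygmund inequality, $F_a\ge1/2$ with probability at least $n^{-O(1)}$. Also, $\log F_a$ is a $u$-Lipschitz function of a standard Gaussian vector. So Gaussian concentration shows that $\log F_a\ge-O(u\sqrt{\log n})=-o(u^2)$ with probability at least $0.9$. Consequently, there is $\theta\perp W$ with
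\[
|\theta|=(1+O(\eta))u,\qquad K_1(\theta),\ K_2(\sigma\theta)\ge(1-O(\eta))u^2/2 .
\]
Take $e=\theta/|\theta|$. Choosing the window that contributes most to $K_1(\theta)$, we find $h_1$ with $|\theta|h_1-I_1(h_1)\ge(1-O(\eta))u^2/2$. Together with~\eqref{eq:rate}, this gives $h_1=(1+O(\sqrt\eta))u$. Completing the square, we also get $\frac{1-2\eta}2h_1^2-I_1(h_1)\ge-O(\eta)u^2$. In the same way we find $h_2=\sigma(1+O(\sqrt\eta))u$ with $\frac{1-2\eta}2h_2^2-I_2(h_2)\ge-O(\eta)u^2$. Let the other heights be typical. By~\eqref{eq:rate}, they are $O(\sqrt{\log n})=o(u)$. The left-hand side of~\eqref{eq:compare} is now at least
\[
\big(\lambda(1-O(\sqrt\eta))-O(\eta)-o(1)\big)u^2,
\]
which tends to infinity. This contradiction proves the claim.

\medskip\noindent\emph{Step 4: removing the logarithmic loss.}
Let $\theta_a$ maximize $K_a(\theta)-\frac{1+5\eta}2|\theta|^2$. Then $K_a(\theta_a)\ge0$, and $|\theta_a|^2=O(\log n)$ by~\eqref{eq:mgf}. Multiply the current law of $y_a$ by $\exp(\ip{\theta_a}{Z_a}-K_a(\theta_a))$, which is at most $e^{o(n)}$, and call the result $\mu_a'$. By~\eqref{eq:small}, $\mu_a'\le e^{2\eta^2n}\mu_a$. From now on, the $y_a\sim\mu_a'$ are independent. By the choice of $\theta_a$, the vectors $\xi_a=Z_a-(1+5\eta)\theta_a$ satisfy
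\begin{equation}\label{eq:subg}
\E e^{\ip\theta{\xi_a}}\le e^{(1+5\eta)|\theta|^2/2}\ \text{ for all $\theta$},\qquad|\xi_a|^2=(1+O(\eta))n .
\end{equation}
Put $T_{ab}=q_{ab}/(r_ar_b\sqrt n)$. By~\eqref{eq:target}, Step 3 and~\eqref{eq:subg}, the difference $T_{ab}-\ip{\xi_a}{\xi_b}/\sqrt n$ tends to $0$ in probability. The law of $x_a=c_a+r_ay_a$ is bounded by a multiple of $\nu_a$, and $\Lambda$ is monotone. So it suffices to prove that
\[
\int_{\R^P}\varphi(\tau)\,d\tau>0,\qquad\text{where }\varphi(\tau)=\E e^{i\sum\tau_{ab}T_{ab}}.
\]

\medskip\noindent\emph{Step 5: large frequencies.}
Let $\|\tau\|_\infty=|\tau_{ab}|=t\sqrt n$, and condition on all points except $y_a,y_b$. By~\eqref{eq:expand}, Lemma~\ref{lem:mehler} applies to the laws of $y_a,y_b$, and also to the laws of their translates $\xi_a,\xi_b$.

For $t\le1/4$, we use $\xi_a,\xi_b$. By~\eqref{eq:subg},
\[
|\varphi(\tau)|\le\exp\Big(nt^2\Big(\frac14+\frac{1+t^2}2-1+O(\eta)\Big)\Big)\le e^{-\|\tau\|_\infty^2/8}.
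\]
For $t>1/4$, we use $y_a,y_b$. The exponent in the definition of $\mathcal E_t$ equals $\frac12|y|^2-\frac{1+t^2}2|y-z|^2$, where $z=ty'/\sqrt{1+t^2}$. For all $s>0$, \eqref{eq:frostman} and Stirling's formula give
\[
\int e^{-s|y-z|^2/2}\,d\mu_a(y)\le\int_0^\infty e^{-v}\Big(\frac{2v}{sn}\Big)^{\kappa n/2}dv\le n(es)^{-\kappa n/2}.
\]
Hence $\mathcal E_t(\mu_a')\le e^{\eta n}(1+t^2)^{-\kappa n/2}$, and so $|\varphi(\tau)|\le(1+t^2)^{-n/8}$. This range contributes $o(1)$ to the integral.

We can therefore choose $M\ge2$, depending only on $m$, such that the integral of $|\varphi|$ over $\|\tau\|_\infty>M$ is less than $1/2$ for large $n$.

\medskip\noindent\emph{Step 6: small frequencies.}
Let $\|\tau\|_\infty\le M$. In the expression $\E\exp\big(i\sum\tau_{ab}\ip{\xi_a}{\xi_b}/\sqrt n\big)$, we replace the $\xi_a$, one at a time, by independent standard Gaussian vectors. Consider the Hilbert space valued map $\Psi(y)=\bigoplus_{j\ge0}n^{-j/4}y^{\otimes j}/\sqrt{j!}$, for which $\ip{\Psi(y)}{\Psi(y')}=e^{\ip y{y'}/\sqrt n}$.

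Replacing $\xi=\xi_a$ by a Gaussian vector $\gamma$ changes the expression by
\[
\E\,\omega\big(e^{i\ip v\xi/\sqrt n}-e^{i\ip v\gamma/\sqrt n}\big),
\]
where $|\omega|=1$ and $v$ depend only on the other vectors. Moreover, $\E e^{\ip\theta v}\le e^{s|\theta|^2/2}$ with $s=2mM^2$. Expanding the exponentials and applying the Cauchy--Schwarz inequality, we bound the change by $|\E\,\omega\Psi(v)|\cdot|\E\Psi(\xi)-\E\Psi(\gamma)|$. Let primes denote independent copies. Using the bound on $\E e^{\ip\theta v}$ twice, we get
\[
|\E\,\omega\Psi(v)|^2\le\E e^{\ip v{v'}/\sqrt n}\le\E e^{s\ip\gamma{\gamma'}/\sqrt n}=e^{s^2/2}+o(1).
\]
Similarly, by~\eqref{eq:subg},
\[
|\E\Psi(\xi)-\E\Psi(\gamma)|^2=\E e^{\ip\xi{\xi'}/\sqrt n}-2\E e^{|\xi|^2/(2n)}+\E e^{\ip\gamma{\gamma'}/\sqrt n}\le O(\eta)+o(1).
\]
After all replacements, the central limit theorem applies. We conclude that
\[
\varphi(\tau)=e^{-|\tau|^2/2}+O(\sqrt\eta)+o(1)\quad\text{for }\|\tau\|_\infty\le M .
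\]
The integral of $e^{-|\tau|^2/2}$ over this cube exceeds $2$. Since $\eta$ is small in terms of $m$, the real number $\int\varphi$ is positive.
\end{proof}

\section{Applications}

\subsection{Euclidean Ramsey theory and dense sets}

Theorems~\ref{th:lower} and~\ref{th:density} both follow from one counting statement.

\begin{Proposition}\label{prop:main}
Fix $\alpha>(1+1/\varrho)^{-1}$. Let $n$ be large and $L=4n^2$. Then every measurable $f:[0,L]^n\to[0,1]$ with $\int f\ge\alpha^nL^n$ satisfies $\Lambda(f)>0$.
\end{Proposition}

Indeed, together with Lemma~\ref{lem:transfer} this gives $\chi(\R^n,\triangle^k)>\alpha^{-n}$ for large $n$, which is Theorem~\ref{th:lower}. Next, a measurable set of upper density greater than $\alpha^n$ has a compact subset $A$ of measure at least $\alpha^nL^n$ in a translate of $[0,L]^n$. Since $\Lambda(\mathbf 1_A)>0$, the origin lies in the compact image of $A^m$ under $(q_{ab})$. So $A$ contains the simplex, and Theorem~\ref{th:density} follows.

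\begin{proof}[Proof of Proposition~\ref{prop:main}]
Choose $\eps\in(0,1/10)$ such that $\varrho'=\varrho+5\eps$ and $s_1=1-4\eps$ satisfy $\alpha(1+s_1/\varrho')>1$. Extend $f$ by zero. Let $G$ be the compact set of all $z$ such that the average of $f$ over $B(z,\eps\sqrt n)$ is at least $\alpha^n/4$. These averages are at most $1$, their integral is at least $\alpha^nL^n$, and they vanish outside a cube of volume $(L+2\sqrt n)^n\le2L^n$. So $\vol G\ge\alpha^nL^n/2$. For $z\in G$, let $\nu_z$ be the probability measure proportional to $f$ on $B(z,\eps\sqrt n)$. Its density is at most $e^{Cn}f$, where $C$ depends only on $\alpha$ and $\eps$.

\medskip\noindent\emph{A radius of slow growth.}
Let $v(s)$ be the volume of $\{y:\dist(y,G)\le s\sqrt n\}$. Then $v(s)\le(L+2(1+s)\sqrt n)^n$, and this bound divided by $(\varrho'+s)^n$ decreases in $s$. So for large $n$ and all $s\ge s_1$,
\[
\frac{v(s)}{(\varrho'+s)^n}\le\frac{2L^n}{(\varrho'+s_1)^n}<\frac{v(0)}{(\varrho')^n}.
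\]
Hence $v(s)/(\varrho'+s)^n$ attains its maximum at some $s_0<s_1$. Put $R=\varrho+s_0+4\eps$, so that $1/\sqrt2<R<R+\eps=\varrho'+s_0<3$. By maximality,
\[
v(s_0+s)\le v(s_0)\,e^{ns/(R+\eps)}\quad\text{for all }s\ge0 .
\]
Let $V_0(y)=\frac{\sqrt n}R\max\{0,\dist(y,G)-s_0\sqrt n\}$, and call $y$ \emph{far} if $\dist(y,G)>(s_0+\eps)\sqrt n$. We have $\int e^{-V_0}\ge v(s_0)$, while
\[
\int_{\text{far}}e^{-V_0}\le\int_\eps^\infty\frac nR\,e^{-ns/R}\,v(s_0+s)\,ds\le\frac3\eps\,e^{-\eps^2n/9}\,v(s_0).
\]
We regularize $V_0$ by a sup-convolution, as in~\cite{LL}. Put $K=20/\eps^2$ and $V_1(y)=\sup_z\big(V_0(z)-\frac K2|y-z|^2\big)$. This function is $\frac{\sqrt n}R$-Lipschitz, $V_1+\frac K2|y|^2$ is convex, and $0\le V_1-V_0\le n/K$. After mollifying $V_1$, we get a smooth function $V$ with bounded Hessian such that
\begin{equation}\label{eq:V}
|\nabla V|\le\sqrt n/R,\qquad\nabla^2V\succeq-KI,\qquad|V-V_0|\le n/K+1 .
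\end{equation}
Let $\pi$ be the probability measure proportional to $e^{-V}$. Since $2/K<\eps^2/9$, the far points have $\pi$-measure $o(1)$.

\medskip\noindent\emph{Coupled diffusions.}
Choose $T$ large and then $\eps_1\in(0,\eps)$ small, both depending only on $\eps$, so that
\begin{equation}\label{eq:T}
(1-2\eps_1^2)(1-e^{-T/9})>1-\eps/3,\qquad2T\eps_1^2e^{2KT}<\eps^2 .
\end{equation}
Take $\delta$ from Proposition~\ref{prop:round} for our $C$. Take $U$ from Lemma~\ref{lem:ivt} for $\eps_1$, $\delta$ and $B=1+2T+2\sqrt T$. None of these depends on $n$.

Let $W^1,W^2,\dots$ be independent standard Brownian motions in $\R^n$. For $u=(u^1,u^2,\dots)\in U$, the process $W^u=\sum_ju^jW^j$ is again a standard Brownian motion. Starting from a common independent point $Y_0\sim\pi$, run the Langevin diffusions
\[
dY^u_t=-\nabla V(Y^u_t)\,dt+\sqrt2\,dW^u_t,\qquad u\in U .
\]
The measure $\pi$ is stationary for each of them, so with probability $1-o(1)$ no $Y^u_T$ is far. Also, $|Y_t^u-Y_0|\le2t\sqrt n+\sqrt2\,|W_t^u|$.

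Fix $u_1,\dots,u_l\in U$, and write $Y^a=Y^{u_a}$, $\sigma=\spr(u_1,\dots,u_l)$ and $Q=\spr(Y^1,\dots,Y^l)^2/n$. By It\^o's formula,
\[
dQ=2(\sigma^2-J)\,dt+dM,\qquad J=\frac1{ln}\sum_a\ip{Y^a-\bar Y}{\nabla V(Y^a)},
\]
where $M$ is a martingale with quadratic variation $O\big(\frac1n\int_0^TQ\,dt\big)$. Since $\E Q_t=O(1)$, we have $\sup_{t\le T}|M_t|\to0$ in probability. By~\eqref{eq:V},
\[
J=\frac1{l^2n}\sum_{a<b}\ip{Y^a-Y^b}{\nabla V(Y^a)-\nabla V(Y^b)}\ge-KQ,\qquad
J\le\frac{\sqrt Q}R\le\frac12+\frac Q{2R^2}.
\]
As $Q_0=0$, Gr\"onwall's inequality shows that with probability $1-o(1)$,
\[
R^2(2\sigma^2-1)\big(1-e^{-T/R^2}\big)-o(1)\le Q_T\le2T\sigma^2e^{2KT}+o(1).
\]
If the $u_a$ form a set of diameter at most $\eps_1$, then $\sigma\le\eps_1$, and~\eqref{eq:T} gives $\sqrt{Q_T}\le\eps$. If their centroid has norm at most $\eps_1$, then $\sigma^2\ge1-\eps_1^2$, and~\eqref{eq:T} gives $\sqrt{Q_T}\ge R-\eps$.

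\medskip\noindent\emph{Returning to the set.}
Let $z(u)$ be a point of $G$ nearest to $Y_T^u$, chosen measurably. Given the diffusions, sample $X_u\sim\nu_{z(u)}$ independently for $u\in U$. With probability $1-o(1)$, all $|X_u-Y_T^u|\le(s_0+2\eps)\sqrt n$. Then the vectors $x_u=(X_u-Y_0)/\sqrt n$ have norm at most $B$, again with probability $1-o(1)$. In the two cases above, their spread is respectively
\[
\text{at most }\ \eps+(s_0+2\eps)\le1-\eps\qquad\text{and at least }\ (R-\eps)-(s_0+2\eps)=\varrho+\eps .
\]
So with probability $1-o(1)$ the hypotheses of Lemma~\ref{lem:ivt} hold, and some $m$ of the points $X_u$, with distinct indices, satisfy $\max|q_{ab}|\le\delta n$.

Hence some fixed tuple of distinct $u_1,\dots,u_m$ has this property with probability at least $p=|U|^{-m}/2$. Fix an outcome of the diffusions for which the conditional probability is at least $p$. The measures $\nu_{z(u_1)},\dots,\nu_{z(u_m)}$ then satisfy the hypotheses of Proposition~\ref{prop:round}, so their $\Lambda$ is positive. Their densities are at most $e^{Cn}f$, and thus $\Lambda(f)>0$.
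\end{proof}

\subsection{Large simplices}

Here we prove Theorem~\ref{th:upper}. As in~\cite{LR,Pro}, we build one dense simplex-free set and cover the space by its translates. Our set comes from the standard random construction of multiple packings, cf.~\cite{Blin}. In this section, the forbidden simplex has side $\sqrt2$.

Fix $r<\sqrt{1-1/l}$. Suppose that a set $\mathcal C\subset\R^n$ has all pairwise distances greater than $2$, and that no $l$ of its points have spread at most $2$. We claim that the union of the disjoint balls $B(c,r)$, $c\in\mathcal C$, is simplex-free.

Assume that it contains a simplex with center $o$. Any $j$ vertices have squared spread $1-1/j$, so each ball contains at most $l-1$ of them. If $B(c,r)$ contains $j\ge1$ vertices, then their centroid is at distance less than $1/\sqrt j$ from both $c$ and $o$. So $|c-o|<2/\sqrt j$. In particular, the centers of all the balls used lie in $B(o,2)$, and so there are at most $l-1$ of them. Three centers have squared spread greater than $4/3$, so at most two balls contain three or more vertices. Therefore $m\le2(l-1)+2(l-1)<m$, a contradiction.

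It remains to find a dense periodic $\mathcal C$. Let $\omega_n=\vol B(0,1)$. The tuples $(c_2,\dots,c_l)$ with $\spr(0,c_2,\dots,c_l)\le2$ form an ellipsoid of volume
\[
l^{n/2}(4l)^{(l-1)n/2}\omega_{(l-1)n}=\big(\omega_n(\beta_0+o(1))^n\big)^{l-1},\qquad\beta_0=2\sqrt{\tfrac l{l-1}}\;l^{1/(2l-2)}>2 .
\]
Fix $\beta>\beta_0$. Take $N=\lfloor(20l)^n/(\omega_n\beta^n)\rfloor$ independent uniform points on the torus $\R^n/(20l\Z)^n$. The expected number of $l$-tuples of spread at most $2$ is $o(N)$, and so is that of pairs at distance at most $2$. Delete one point from each such tuple and pair, and lift the rest to $\R^n$. For some outcome, this gives a set $\mathcal C$ as above with at least $N/2$ points per period.

The slightly smaller balls $B(c,r-r/n)$ have density $\Omega((r/\beta)^n)$. The torus has an $(r/n)$-net of size $n^{O(n)}$. By the union bound, $O\big((\beta/r)^n\,n\log n\big)$ random translates of the union of the smaller balls cover this net with positive probability. The same translates of the union of the original balls then cover $\R^n$. We color each point by the first translate containing it. Letting $\beta\to\beta_0$ and $r\to\sqrt{1-1/l}$ completes the proof.

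\section{Open problems}

{\bf 1.} The base for a fixed $k$ remains unknown. For $k=1$, it now lies between $1+\sqrt2=2.414...$ and $3\sqrt3/2=2.598...$ Our argument uses only neighborhoods of radius less than $1$, where the forbidden distance is $\sqrt2$. Can bounds for spherical codes be used to exploit larger ones?

{\bf 2.} As $k$ grows, does the base approach $2$ at the rate $1/k$, at the rate $\log k/k$, or at some rate in between?

{\bf 3.} Lemma~\ref{lem:ivt} is proved by compactness, so we get no useful range of $k=k(n)$. How fast may $k$ grow while $\chi(\R^n,\triangle^k)$ stays exponential? In particular, we do not settle the question from~\cite{KSZ} of whether $\chi(\R^{2n},\triangle^n)$ tends to infinity.

{\bf 4.} Regularity of the simplex is used in the symmetrization in Lemma~\ref{lem:ivt}. What is the analogue of Theorem~\ref{th:lower} for other non-degenerate simplices?

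\end{document}
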